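\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{keylemma}{Key Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\ten}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\iso}{\stackrel{\sim}{\to}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}

\begin{document}

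\title[Hodge numbers and derived equivalence]
{On the Hodge Numbers of Derived Equivalent Varieties
of Large Albanese Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all Hodge numbers of a smooth complex projective variety of
maximal Albanese dimension are determined by its derived category. The same
holds if the general fibre of the Albanese map is a curve or is of general type.
The proof also shows that such a variety and any one of its Fourier--Mukai
partners have the same number of points in almost all reductions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main theorem}
Let $X$ and $Y$ be smooth connected complex projective varieties. Suppose that
they are \emph{derived equivalent}, i.e.\ that there is a $\C$-linear triangle
equivalence between their bounded derived categories of coherent sheaves
$D(X)$ and $D(Y)$. We will show that
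\begin{equation}\label{hodge}
h^{i,j}(X)=h^{i,j}(Y)\qquad\text{for all } i,j
\end{equation}
whenever the general fibre of the Albanese map of $X$ has dimension at most
one. This includes the varieties of maximal Albanese dimension. There is no
restriction on the dimension or the Kodaira dimension of $X$, and $X$ need not
be minimal. We also obtain (\ref{hodge}) if the general fibre of the Albanese
map is of general type, or if the general fibre of the Iitaka fibration is
birational to an abelian variety. The precise conditions are in
Corollary~\ref{main}.

\subsection{Motivation}
The equality (\ref{hodge}) is conjectured for all derived equivalent $X$ and
$Y$. It would follow from Orlov's conjecture on motives \cite{Orlov05}, and it
is discussed in \cite{PS}. Hochschild homology only gives the invariance of the
sums $\sum_{i-j=c}h^{i,j}$. In positive characteristic, the analogous statement
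is false \cite{AB}.

Popa and Schnell \cite{PS} proved the invariance of $h^{0,1}$ and deduced the
conjecture for threefolds. Abuaf \cite{Abuaf} obtained results on fourfolds,
and Taelman \cite{Taelman} treated hyperk\"ahler varieties. If $\omega_X$ or its
inverse is big, then $X$ and $Y$ are $K$-equivalent by Kawamata
\cite{Kawamata}, and (\ref{hodge}) follows by $p$-adic or motivic integration
(cf.\ \cite{Baty}, \cite{Ito}).

The work closest to ours is that of Caucci--Pareschi \cite{CP} and
Caucci--Lombardi--Pareschi \cite{CLP}. For varieties of maximal Albanese
dimension, \cite{CP} gives the invariance of the numbers $h^{0,j}$. In
\cite{CLP}, all Hodge numbers are obtained when $\omega_X$ or its inverse is
ample relative to the Albanese map, for example when this map is finite. The
remaining Hodge numbers in the generically finite case were left open. Note
that $X$ and $Y$ need not be birational here, as is shown by an abelian variety
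and its dual.

\subsection{Generalization, point counts}
We prove a statement about the equivalence itself. The support of its kernel
determines rational fibrations of $X$ and $Y$ over a common base, whose fibres
have numerically trivial canonical bundle (\ref{base}). Suppose that the
canonical cover of the general fibre is an abelian variety. Then, by
Theorem~\ref{main}, suitable models $\cx$ and $\cy$ over a finitely generated
ring $R$ satisfy
\begin{equation}\label{counts}
\#\cx(\Fq)=\#\cy(\Fq)\qquad\text{for every homomorphism } R\to\Fq .
\end{equation}
This implies (\ref{hodge}).

We do not prove the conjecture for arbitrary $X$. For instance, our method says
nothing if $X$ is a simply connected Calabi--Yau variety and the common base is
a point.

\subsection{Integration along the fibres}
As in Batyrev's theorem \cite{Baty}, we write the two sides of (\ref{counts}) as
$p$-adic integrals. We compare these integrals fibre by fibre with the help of
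Tate duality. This idea is due to Groechenig--Wyss--Ziegler \cite{GWZ}, who used
it for dual Hitchin fibrations. To apply it to a derived equivalence, we need to
answer three questions.
\begin{itemize}
\item[(1)] Does the equivalence induce equivalences between the fibres over all
$p$-adic points of an open part of the base?
\item[(2)] These fibres are torsors under abelian varieties. If one of two
derived equivalent torsors has a rational point, does the other have one too?
\item[(3)] The fibrations are only rational maps, and we know nothing about
their degenerate fibres. How can the two volume forms be compared near the
boundary?
\end{itemize}
Question (1) is answered in \ref{fibres}. Related descent statements are due to
Toda \cite{Toda} and Lieblich--Olsson \cite{LO}. Over $\Q$, the answer to (2) is
negative \cite{AAFH}; see also \cite{AKW} for derived equivalences of torsors.
We show in \ref{points} that over $p$-adic fields it is positive. For (3), we
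show that the two measures on the base differ by the absolute value of a
rational function. The Lang--Weil estimates then prevent this function from
having a pole (\ref{comparison}).

\subsection{Organization of the article}
Section 2 constructs the common base and the equivalences between the fibres.
Section 3 compares the volumes of derived equivalent torsors over a $p$-adic
field. Section 4 contains the main theorem, some classes of examples and the
proof. The appendix treats $p$-adic measures and does not involve derived
categories.

\section{The fibrations attached to an equivalence}

Let $k$ be a field of characteristic zero and let $X$, $Y$ be smooth projective
geometrically connected $k$-varieties. Let $\Phi:D(X)\to D(Y)$ be a $k$-linear
equivalence. After recalling the properties of its kernel (\ref{kernel}), we
restrict $\Phi$ to open subsets (\ref{opens}), lift it to the $\Gm$-torsors of
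the canonical bundles (\ref{torsor}) and pass to fibres (\ref{fibres}). The
common base is constructed in \ref{base}. We write $\Dqc(W)$ for the stable
$\infty$-category of quasi-coherent complexes on a scheme $W$.

\subsection{The kernel}\label{kernel}
The facts in this subsection can be found in \cite[Ch.~5 and 6]{Huy}. The
functor $\Phi$ is given by a kernel $P\in D(X\times Y)$, and $X$ and $Y$ have
the same dimension $n$. Let $p_X$ and $p_Y$ be the projections. The complexes
$P^\vee\ten p_X^*\omega_X[n]$ and $P^\vee\ten p_Y^*\omega_Y[n]$ are both kernels
for $\Phi^{-1}$. So there is an isomorphism
\[
\gamma: P\ten p_X^*\omega_X\iso P\ten p_Y^*\omega_Y ,
\]
which we fix. By iteration, it yields isomorphisms $\gamma^j$ for the powers
$\omega^j$, $j\in\Z$.

Let $Z\subset X\times Y$ be the support of $P$. It is also the support of the
inverse kernel. The fibres of $Z\to X$ and $Z\to Y$ are nonempty and connected.
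For every smooth projective curve $C$ mapping to $Z$, we have
\begin{equation}\label{degrees}
\deg (p_X^*\omega_X|_C)=\deg (p_Y^*\omega_Y|_C).
\end{equation}
Indeed, the pullback of $P$ to $C$ has a cohomology sheaf of positive rank, and
it suffices to apply $\gamma$ to this sheaf and compare degrees.

\subsection{Matching open subsets}\label{opens}
We say that open subsets $U\subset X$ and $V\subset Y$ \emph{match} if they have
the same preimage in $Z$. In this case, the restrictions of $P$ to $U\times Y$
and to $X\times V$ are both supported on $U\times V$, and the same holds for the
inverse kernel. Hence restriction to $U$ and $V$ commutes with the convolution
of these kernels. So $P_U=P|_{U\times V}$ is an invertible kernel. It defines an
equivalence $\Phi_U:\Dqc(U)\to\Dqc(V)$.

\begin{lemma}
There is an isomorphism of graded $k$-algebras
\[
\bigoplus_{j\in\Z}\Gamma(U,\omega_X^j)\iso
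\bigoplus_{j\in\Z}\Gamma(V,\omega_Y^j),\qquad s\mapsto s',
\]
characterized by the equality
$\gamma^j\circ(1\ten p_X^*s)=1\ten p_Y^*s'$ of morphisms
$P_U\to P_U\ten p_Y^*\omega_Y^j$.
\end{lemma}

\begin{proof}
Convolution with $P_U$ in the second variable is an equivalence from
$\Dqc(U\times U)$ to $\Dqc(U\times V)$. It sends $\co_\Delta$ to $P_U$ and is
linear over the first factor. Therefore $s\mapsto 1\ten p_X^*s$ is a bijection
\[
\Gamma(U,\omega_X^j)\to\Hom(P_U,P_U\ten p_X^*\omega_X^j).
\]
The same holds for $V$, and $\gamma^j$ identifies the two targets. The resulting
bijection is multiplicative, because multiplication by a section commutes with
all morphisms.
\end{proof}

\subsection{The torsor of the canonical bundle}\label{torsor}
Let $\wt X\to X$ be the relative spectrum of $\bigoplus_{j\in\Z}\omega_X^j$. It
is a $\Gm$-torsor, and a point of $\wt X$ above $x$ is a trivialization of the
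line $\omega_{X,x}$. Define $\wt Y$ in the same way. Let $\wt U$ and $\wt V$ be
the preimages of matching open subsets $U$ and $V$. Then Lemma~\ref{opens}
provides an isomorphism $\Gamma(\wt U,\co)\iso\Gamma(\wt V,\co)$.

For a smooth $k$-variety $W$, the $k$-linear colimit preserving endofunctors of
$\Dqc(W)$ form the category $\Dqc(W\times W)$, cf.\ \cite{BFN}. So the complex
of endomorphisms of the identity functor is $R\Hom(\co_\Delta,\co_\Delta)$. It
has no cohomology in negative degrees, and its $H^0$ is $\Gamma(W,\co)$.

\begin{lemma}
There is a $k$-linear equivalence $\wt\Phi:\Dqc(\wt U)\to\Dqc(\wt V)$ which
induces the map $s\mapsto s'$ on the degree zero endomorphisms of the identity
functors.
\end{lemma}

\begin{proof}
The algebra $\bigoplus_{j\in\Z}\omega_X^j$ is obtained from the tensor algebra
on $\omega_X$ by inverting the generator. So an object of $\Dqc(\wt U)$ is an
object $E$ of $\Dqc(U)$ together with an isomorphism
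$\theta:\omega_X\ten E\to E$. The map $\gamma$ gives an isomorphism of functors
$\Phi_U(\omega_X\ten{?})\iso\omega_Y\ten\Phi_U(?)$. Hence $\Phi_U$ induces an
equivalence $\wt\Phi$ between the categories of pairs $(E,\theta)$.

A section $s\in\Gamma(U,\omega_X^j)$ acts on the underlying object $E$ as the
composition of $s:E\to\omega_X^j\ten E$ with $\theta^j$. By the definition of
$s'$, the functor $\Phi_U$ takes this composition to the action of $s'$ on the
underlying object of $\wt\Phi(E,\theta)$. A function on $\wt V$ is determined by
its action on the underlying object of $\co_{\wt V}$. The claim follows.
\end{proof}

\subsection{Passing to fibres}\label{fibres}
Let $S=\Spec\Lambda$ be an affine $k$-variety and $\wt f:\wt U\to S$ a
morphism. Let $\wt g:\wt V\to S$ be the morphism which corresponds to it under
$s\mapsto s'$.

\begin{proposition}
Suppose that $\wt f$ and $\wt g$ are smooth and projective. For every field $K$
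containing $k$ and every $\sigma\in S(K)$, there is a $K$-linear equivalence
$D(\wt U_\sigma)\iso D(\wt V_\sigma)$.
\end{proposition}

\begin{proof}
An action of the monoidal category $\Dqc(S)$ on the $k$-linear category
$\Dqc(\wt V)$ is the same as a morphism of $E_2$-algebras over $k$ from
$\Lambda$ to the endomorphisms of the identity functor \cite[\S4.8.5]{Lurie}.
Since $\Lambda$ is connective, such a morphism factors uniquely through the
connective cover of its target. By \ref{torsor}, this cover is the discrete ring
$\Gamma(\wt V,\co)$. So the action is determined by the ring homomorphism
$\Lambda\to\Gamma(\wt V,\co)$. Lemma~\ref{torsor} now shows that $\wt\Phi$ is an
equivalence of $\Dqc(S)$-modules.

We extend scalars along $\Lambda\to K$. As $\wt f$ and $\wt g$ are flat, we get
a $K$-linear equivalence $\Dqc(\wt U_\sigma)\iso\Dqc(\wt V_\sigma)$. It remains
to restrict it to the compact objects.
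\end{proof}

\subsection{The common base}\label{base}
Now let $k=\C$. Call $x,x'\in X$ \emph{linked} if there is a $y\in Y$ such that
$(x,y)$ and $(x',y)$ both lie in $Z$. Let $L_m\subset X\times X$ be the set of
pairs joined by a chain of $m$ links. The $L_m$ are closed and increase with
$m$. Their union is an equivalence relation.

The subsets of $X$ which generate this relation are the fibres of $Z\to Y$, so
they are connected. We can therefore use the quotient theorem of Campana
\cite{Campana} (see also \cite[IV.4.16]{Kollar}). It states that, for the
equivalence relation generated by a proper algebraic family of connected
subsets covering a normal projective variety, there is a proper surjective
morphism from a dense open subset to a variety, whose very general fibres are
equivalence classes. For the role of the support of the kernel, compare
\cite{Kawamata} and \cite{Toda}.

\begin{proposition}
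There are matching dense open subsets $U\subset X$ and $V\subset Y$, a smooth
affine variety $B$, and smooth projective surjections $f:U\to B$ and
$g:V\to B$ with the following properties.
\begin{itemize}
\item[a)] The fibres of $f$ are connected, and they are equivalence classes.
Moreover, $U\times_BU\subset L_m$ for some $m$.
\item[b)] We have $(f^*a)'=g^*a$ for all $a\in\co(B)$. The maps $fp_X$ and
$gp_Y$ agree on $Z\cap(U\times V)$.
\item[c)] The fibres of $f$ have numerically trivial canonical bundle.
\end{itemize}
\end{proposition}

\begin{proof}
a) Let $f:U\to B$ be given by the quotient theorem. Consider the set of $b\in B$
such that a point of $f^{-1}(b)$ is linked to a point outside $f^{-1}(b)$. It is
constructible and contains no very general point. After shrinking $B$, it is
empty. We may also assume that $B$ is smooth and affine and that $f$ is smooth
with connected fibres. Then $U\times_BU$ is irreducible. Its very general points
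lie in the union of the closed sets $L_m$. Since $\C$ is uncountable, one of the
$L_m$ contains $U\times_BU$.

b) Let $V$ be the image in $Y$ of the preimage of $U$ in $Z$. As $U$ is a union
of equivalence classes, the sets $U$ and $V$ have the same preimage $Z_U$ in
$Z$. So $Y\setminus V$ is the image of the closed set $Z\setminus Z_U$, and $V$
is open. Define $g$ by $g^*a=(f^*a)'$. The function $p_X^*f^*a-p_Y^*g^*a$ acts
by zero on $P_U$, so it vanishes on $Z_U$. The morphism $g$ is proper and
surjective, because $Z_U\to B$ is proper and surjective and $Z_U\to V$ is
surjective. It becomes smooth when we shrink $B$.

c) Suppose that $\omega_X$ has degree zero on all curves in a closed subset
$N\subset X$. Every curve in the image of $N$ under the correspondence $Z$ is
dominated by a curve in $Z$ lying over $N$. So $\omega_Y$ has degree zero on it
by (\ref{degrees}). The same argument applies from $Y$ to $X$. If we start from
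a point $x\in U$, we find by induction that $\omega_X$ has degree zero on all
curves in $\{x'\mid (x,x')\in L_m\}$. By a), this set contains the fibre $F$
through $x$. Finally, $\omega_F\cong\omega_X|_F$.
\end{proof}

A smooth projective variety $F$ with numerically trivial canonical bundle has
$\omega_F^r\cong\co_F$ for some $r\geq1$, by \cite{Beauville}. For the smallest
such $r$, the associated connected cyclic \'etale cover of degree $r$ is the
\emph{canonical cover} of $F$.

\section{Torsors over local fields}

We show here that derived equivalent torsors under abelian varieties have the
same $p$-adic volume. The two ingredients are Orlov's description of the
equivalences (\ref{orlov}) and Tate duality. They are applied to the existence
of rational points in \ref{points} and to the volumes in \ref{isogenies} and
\ref{key}. We write $A^t$ for the dual of an abelian variety $A$.

\subsection{Orlov's isomorphism}\label{orlov}
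Let $K$ be a field of characteristic zero. Let $T$ and $T'$ be torsors under
abelian varieties $A$ and $A'$ over $K$, and let $\Psi:D(T)\to D(T')$ be a
$K$-linear equivalence. We have $\Pic^0_{T/K}=A^t$. Over $\overline K$, a point
$(a,\ell)$ of $A\times A^t$ defines an autoequivalence $\tau_{a,\ell}$ of
$D(T_{\overline K})$, namely translation by $a$ followed by the tensor product
with $\ell$. By Orlov's theorem \cite{Orlov02} (see also \cite[\S9.4]{Huy}),
there is an isomorphism of abelian varieties
\[
\rho:A\times A^t\iso A'\times A'^t
\]
over $\overline K$, characterized by
$\Psi\,\tau_{a,\ell}\,\Psi^{-1}\cong\tau_{\rho(a,\ell)}$. The kernel of $\Psi$
is defined over $K$. Hence $\rho$ commutes with the Galois action and is defined
over $K$ as well. It follows from Poincar\'e's reducibility theorem that $A$ and
$A'$ are isogenous over $K$.

\subsection{Rational points}\label{points}
For the rest of this section, $K$ is a finite extension of $\Q_p$. We identify
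$A^t(K)$ with $\Ext^1_K(A,\Gm)$. An extension of $A$ by $\Gm$ has a connecting
map $H^1(K,A)\to H^2(K,\Gm)=\Q/\Z$. Tate's theorem \cite[I.3]{Milne} states that
the resulting pairing
\[
H^1(K,A)\times A^t(K)\to\Q/\Z
\]
is perfect.

\begin{lemma}
In the situation of \ref{orlov}, if $T$ has a $K$-point, then so does $T'$.
\end{lemma}

\begin{proof}
Let $\ell'\in A'^t(K)$ and write $(0,\ell')=\rho(a,\ell)$. Since $T$ has a
$K$-point, the class $\ell$ is represented by a line bundle on $T$. So
$\tau_{a,\ell}$ is defined over $K$, and so is the kernel $M$ of
$\Psi\tau_{a,\ell}\Psi^{-1}$. Over $\overline K$, this kernel is a line bundle
of class $\ell'$ on the diagonal of $T'\times T'$. The direct image of $M$ under
a projection is therefore a line bundle $L$ on $T'$ of class $\ell'$.

Consider the group scheme $E$ of those automorphisms of the line bundle $L$
which cover a translation of $T'$. It is an extension of $A'$ by $\Gm$. Its
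class in $A'^t(K)$ can be computed over $\overline K$, where it is $\pm\ell'$.
The complement of the zero section in $L$ is an $E$-torsor which lifts $T'$. So
the class of $T'$ pairs to zero with $\ell'$. As $\ell'$ was arbitrary, the
torsor $T'$ is trivial.
\end{proof}

\subsection{Isogenies}\label{isogenies}
An invariant form $\alpha$ of top degree on $A$ defines a measure $|\alpha|$ on
the $K$-points of every $A$-torsor $T$. Let $\vol(T,\alpha)$ be its total mass.
This mass is zero if $T(K)$ is empty and equals $\vol(A,\alpha)$ otherwise. For
an isogeny $\psi:A\to A'$, put
\[
z(\psi)=\frac{\#\coker(A(K)\to A'(K))}{\#\ker(A(K)\to A'(K))}.
\]
This number is multiplicative with respect to compositions and products. For an
invariant form $\alpha'$ of top degree on $A'$, the change of variables formula
gives
\begin{equation}\label{change}
\vol(A',\alpha')=z(\psi)\,\vol(A,\psi^*\alpha').
\end{equation}
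The following facts are well known; compare \cite{GWZ}.

\begin{lemma}
\begin{itemize}
\item[a)] All isogenies $A\to A'$ of degree prime to $p$ have the same value
of $z$.
\item[b)] If $\lambda:A\to A^t$ is a polarization of degree prime to $p$, then
$z(\lambda)=1$.
\end{itemize}
\end{lemma}

\begin{proof}
a) By composing with a fixed isogeny $A'\to A$ of degree prime to $p$, we reduce
to showing that $z(\psi)=1$ if $A'=A$. In this case $\psi^*\alpha$ is a multiple
of $\alpha$, so $z(\psi)$ is a power of $p$ by (\ref{change}). On the other
hand, the kernel and the cokernel on $K$-points are killed by $\deg\psi$. So
$z(\psi)$ is prime to $p$.

b) Let $M=\ker\lambda$ and $N=\coker(A(K)\to A^t(K))$. We have an exact sequence
\[
0\to N\to H^1(K,M)\to\ker\big(H^1(K,A)\to H^1(K,A^t)\big)\to0 .
\]
Since $\lambda$ is symmetric, Tate's theorem shows that the last term is dual to
$N$. So $\#H^1(K,M)=(\#N)^2$. Moreover, $M$ is its own Cartier dual and has
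order prime to $p$. By local duality and the Euler characteristic formula
\cite[I.2]{Milne}, we have
\[
\#H^1(K,M)=\#H^0(K,M)\cdot\#H^2(K,M)=(\#M(K))^2 .
\]
Thus $\#N=\#M(K)$.
\end{proof}

\subsection{Equality of volumes}\label{key}

\begin{keylemma}
Let $T$ and $T'$ be torsors under $A$ and $A'$ which are derived equivalent over
$K$. Suppose that there are polarizations $\lambda$ of $A$ and $\lambda'$ of
$A'$ and an isogeny $\varphi:A\to A'$, all of degree prime to $p$. Then
\[
\vol(T',\alpha')=\vol(T,\varphi^*\alpha')
\]
for every invariant form $\alpha'$ of top degree on $A'$.
\end{keylemma}

\begin{proof}
By Lemma~\ref{points}, applied in both directions, either both torsors are
trivial or both volumes vanish. In view of (\ref{change}), it is enough to show
that $z(\varphi)=1$. The maps
\[
(1\times\lambda')\circ(\varphi\times\varphi)\qquad\text{and}\qquad
\rho\circ(1\times\lambda)
\]
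are isogenies $A\times A\to A'\times A'^t$ of degree prime to $p$. By
Lemma~\ref{isogenies}~b), the values of $z$ on them are $z(\varphi)^2$ and $1$.
By Lemma~\ref{isogenies}~a), these values are equal.
\end{proof}

\section{The main theorem, examples, proof}

We return to an equivalence $\Phi:D(X)\to D(Y)$ over $\C$. The theorem and its
corollary are stated in \ref{main} and illustrated in \ref{examples}. The proof
of the theorem takes up \ref{family} to \ref{proofmain}. We first replace $X$
and $Y$ by $\wt X$ and $\wt Y$, which are fibred by torsors under abelian
varieties. We then choose integral models and show that their integral points
lie over the same subset of the base. This allows us to integrate the Key
Lemma. The corollary is deduced in \ref{proofcor}.

\subsection{The main theorem}\label{main}
Let $f:U\to B$ be as in Proposition~\ref{base}.

\begin{theorem}
Suppose that the canonical cover of the general fibre of $f$ is an abelian
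variety (possibly a point). Then there are a finitely generated ring
$R\subset\C$ and smooth projective models $\cx$ and $\cy$ of $X$ and $Y$ over
$R$ such that
\[
\#\cx(\Fq)=\#\cy(\Fq)
\]
for every homomorphism from $R$ to a finite field $\Fq$. In particular,
$h^{i,j}(X)=h^{i,j}(Y)$ for all $i$ and $j$.
\end{theorem}

Below, a \emph{general fibre} of a rational map is a connected component of a
general fibre of a resolution of this map. The \emph{Albanese dimension} of a
smooth projective variety is the dimension of the image of its Albanese map.

\begin{corollary}
Let $X$ be a smooth connected complex projective variety. Suppose that, for some
integer $m$, one of the following conditions holds.
\begin{itemize}
\item[a)] For the general fibre $G$ of the Albanese map of $X$, the system
$|\omega_G^m|$ is nonempty and maps $G$ to a variety of dimension at least
$\dim G-1$.
\item[b)] The system $|\omega_X^m|$ is nonempty, and the general fibre $G$ of
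the associated rational map has Albanese dimension at least $\dim G-1$.
\end{itemize}
Then the conclusions of the theorem hold for every smooth projective variety $Y$
which is derived equivalent to $X$.
\end{corollary}

\subsection{Examples}\label{examples}
The integer $m$ may be positive, negative or zero. For $m=0$, each of the two
conditions says that $X$ has Albanese dimension at least $\dim X-1$. So the
corollary applies to every smooth projective variety which admits a generically
finite map to an abelian variety, or a map to an abelian variety whose general
fibre is a curve.

Condition a) holds for some $m>0$ if the general fibre $G$ of the Albanese map
has Kodaira dimension at least $\dim G-1$, in particular if it is of general
type. It holds for some $m<0$ if $\omega_G^{-1}$ is big.

Condition b) holds for some $m>0$ if $X$ has nonnegative Kodaira dimension and
the general fibre of its Iitaka fibration is birational to an abelian variety.
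This abelian variety may vary in moduli, and $X$ may have irregularity zero.

\subsection{The families of canonical covers}\label{family}
We begin the proof of the theorem. Let $r$ be the order of the canonical bundle
of the generic fibre of $f$. After shrinking $B$, this is the order on every
fibre, and there is a nowhere vanishing section
$\eta\in\Gamma(U,\omega_X^r)$. It is a unit of the algebra of
Lemma~\ref{opens}. So the corresponding section
$\eta'\in\Gamma(V,\omega_Y^r)$ vanishes nowhere. We obtain smooth projective
morphisms
\[
\wt f=(f,\eta):\wt U\to B\times\Gm,\qquad
\wt g=(g,\eta'):\wt V\to B\times\Gm ,
\]
which correspond to each other in the sense of \ref{fibres}. The fibre of
$\wt f$ over $(b,c)$ is the canonical cover of $f^{-1}(b)$. So the geometric
generic fibre of $\wt f$ is an abelian variety. By Proposition~\ref{fibres}, the
geometric generic fibre of $\wt g$ is derived equivalent to it. Now a smooth
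projective variety in characteristic zero which is derived equivalent to an
abelian variety is an abelian variety \cite{HN}.

The generic fibres of $\wt f$ and $\wt g$ are therefore torsors under the
identity components of their automorphism groups. These are abelian varieties,
and they are isogenous by \ref{fibres} and \ref{orlov}. Thus there is a dense
affine open subset $S\subset B\times\Gm$ over which we have
\begin{itemize}
\item polarized abelian schemes $A$ and $A'$ under which $\wt U_S$ and
$\wt V_S$ are torsors,
\item an isogeny $\varphi:A\to A'$,
\item a nowhere vanishing differential form $\beta$ of top degree on $S$.
\end{itemize}

\subsection{Integral models}\label{models}
All the data introduced so far, including the inverse kernel and the
isomorphisms which exhibit it as an inverse, are defined over a finitely
generated subfield $k\subset\C$. From now on, we view them over $k$. Choose a
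finitely generated ring $R$, smooth over $\Z$ and with fraction field $k$, such
that
\begin{itemize}
\item $X$ and $Y$ extend to smooth projective $R$-schemes $\cx$ and $\cy$,
\item $P$ extends to a perfect complex on $\cx\times_R\cy$, and $\gamma$ extends
to an isomorphism,
\item the degrees of $\varphi$ and of the two polarizations are invertible
in $R$.
\end{itemize}
Let $\wt\cx$ and $\wt\cy$ be the $\Gm$-torsors associated with the relative
canonical bundles. The pullback of $\omega_{\cx/R}$ to $\wt\cx$ is trivial, and
so is the relative cotangent bundle of $\wt\cx\to\cx$. Hence $\wt\cx$ carries a
nowhere vanishing relative form $\Omega_X$ of degree $n+1$. In the same way, we
get $\Omega_Y$ on $\wt\cy$.

Dividing $\Omega_X$ and $\Omega_Y$ by $\beta$, we obtain volume forms on the
fibres of $\wt U_S$ and $\wt V_S$. They correspond to nowhere vanishing
invariant relative forms $\alpha$ on $A$ and $\alpha'$ on $A'$. Define a unit
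$u\in\co(S)^\times$ by
\begin{equation}\label{unit}
\varphi^*\alpha'=u\,\alpha .
\end{equation}

\subsection{Integral points}\label{integral}
Fix a place $R\to\co$ in the sense of \ref{places}, and let $K$ be the fraction
field of $\co$. A point $x\in X(\overline K)$ extends to an integral point of
$\cx$. So the line $\omega_{X,x}^r$ has a canonical lattice and hence a norm
$\|\cdot\|$. The same applies to $Y$.

\begin{lemma}
There is a subset $\Sigma\subset S(K)$ such that
\[
\wt\cx(\co)\cap\wt U_S(K)=\wt f^{-1}(\Sigma),\qquad
\wt\cy(\co)\cap\wt V_S(K)=\wt g^{-1}(\Sigma),
\]
where the preimages are taken in the sets of $K$-points.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{norms}
\|\eta(x)\|=\|\eta'(y)\|
\end{equation}
for every $\overline K$-point $(x,y)$ of $Z\cap(U\times V)$. This point extends
to a point of $\cx\times_R\cy$ with values in the ring of integers $\co'$ of a
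finite extension of $K$. Let $M$ be the derived pullback of $P$ to $\co'$. It is
a perfect complex, and $M[1/p]\neq0$ because $(x,y)\in Z$. Choose generators $e$
and $e'$ of the lattices in $\omega_{X,x}^r$ and $\omega_{Y,y}^r$, and write
$\eta(x)=ce$ and $\eta'(y)=c'e'$. With respect to these generators, $\gamma^r$
becomes an automorphism $\delta$ of $M$. By the definition of $\eta'$, we have
$c\,\delta=c'$ on $M[1/p]$. Choose $i$ such that $H^i(M)$ is not torsion. Then
multiplication by $c'/c$ is an automorphism of the nonzero lattice
$H^i(M)/\text{torsion}$. So $|c|=|c'|$, as claimed.

Now let $b\in B(K)$. By Proposition~\ref{base}, any two $\overline K$-points of
$f^{-1}(b)$ are joined by a chain of links inside this fibre. Moreover, each
$\overline K$-point of $g^{-1}(b)$ is related by $Z$ to a point of $f^{-1}(b)$.
So (\ref{norms}) shows that $\|\eta\|$ and $\|\eta'\|$ are constant on these two
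fibres, with a common value $h(b)$.

A point $z\in\wt U(K)$ above $x$ is a trivialization of $\omega_{X,x}$. It is
integral if and only if it preserves the norm, i.e.\ if and only if
$|\eta(z)|=\|\eta(x)\|$. The same holds for $\wt V$. So we can take
$\Sigma=\{(b,c)\in S(K)\mid |c|=h(b)\}$.
\end{proof}

\subsection{Proof of the theorem}\label{proofmain}
For a given place, the canonical measure on $\wt\cx(\co)$ is $|\Omega_X|$
(cf.\ \ref{places}). Let $\nu_X$ be the direct image under $\wt f$ of its
restriction to $\wt\cx(\co)\cap\wt U_S(K)$. Define $\nu_Y$ in the same way. By
Lemma~\ref{integral} and Fubini's theorem for smooth morphisms
\cite[\S7.6]{Igusa}, the densities of $\nu_X$ and $\nu_Y$ with respect to
$|\beta|$ at a point $\sigma\in S(K)$ are
\[
\mathbf 1_\Sigma(\sigma)\,\vol(\wt U_\sigma,\alpha_\sigma)
\qquad\text{and}\qquad
\mathbf 1_\Sigma(\sigma)\,\vol(\wt V_\sigma,\alpha'_\sigma).
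\]
The torsors $\wt U_\sigma$ and $\wt V_\sigma$ are derived equivalent over $K$ by
Proposition~\ref{fibres}. The degrees of $\varphi_\sigma$ and of the
polarizations are prime to $p$. So the Key Lemma applies. Together with
(\ref{unit}), it gives
\[
\vol(\wt V_\sigma,\alpha'_\sigma)
=|u(\sigma)|\,\vol(\wt U_\sigma,\alpha_\sigma).
\]
Thus $\nu_Y=|u|\,\nu_X$ at every place. By Lemma~\ref{comparison}, after
inverting an element of $R$, we have $\#\wt\cx(\Fq)=\#\wt\cy(\Fq)$ for all
$R\to\Fq$. The two sides are $(q-1)\#\cx(\Fq)$ and $(q-1)\#\cy(\Fq)$. This
proves the first assertion.

By a theorem of Katz \cite{Katz}, two complex varieties which have models over a
finitely generated subring of $\C$ with the same numbers of points over all
finite fields have the same $E$-polynomial. For smooth projective varieties,
this means that they have the same Hodge numbers. \qed

\subsection{Proof of the corollary}\label{proofcor}
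Let $x\in U$ be a general point and $F$ the fibre of $f$ through $x$. The bundle
$\omega_X$ is numerically trivial on $F$. We will use the following
observation. If a line bundle is numerically trivial on an irreducible
projective variety, then a section which is nonzero at one point vanishes
nowhere. So the quotient of any other section by this one is constant.

We first show that
\begin{equation}\label{irregularity}
h^0(F,\Omega^1_F)\geq\dim F-1 .
\end{equation}

Suppose that a) holds, and let $a$ be the Albanese map of $X$. Choose a line
bundle $H$ on the Albanese variety such that $a_*\omega_X^m\ten H$ is globally
generated. Let $\pi$ be the rational map given by $a$ and the system
$|\omega_X^m\ten a^*H|$. Its restriction to a general fibre $G$ of $a$ is given
by $|\omega_G^m|$. So the fibre of $\pi$ through the general point $x$ has
dimension at most one at $x$. Let $F_1$ be an irreducible component through $x$
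of the fibre of $a|_F$. By the observation, $\pi$ is defined and constant on
$F_1$. Hence $\dim F_1\leq1$ and $\dim a(F)\geq\dim F-1$. This gives
(\ref{irregularity}).

Suppose that b) holds. By the observation, $F$ does not meet the base locus of
$|\omega_X^m|$, and the associated map is constant on $F$. Choose a resolution
which is an isomorphism outside the base locus. Then $F$ is contained in the
general fibre $G$ through $x$. As $x$ is general, the global $1$-forms of $G$
span a subspace of codimension at most one in the cotangent space of $G$ at $x$.
Their restrictions have the same property on $F$. This gives
(\ref{irregularity}) again.

If $F$ is a point, there is nothing more to check. Otherwise, choose a
Ricci-flat K\"ahler metric on $F$. The holomorphic $1$-forms are parallel for
this metric (cf.\ \cite{Beauville}). By (\ref{irregularity}), we can choose
$\dim F-1$ linearly independent ones. They span a trivial parallel subbundle of
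$\Omega^1_F$, whose orthogonal complement is a holomorphic line bundle. Taking
determinants, we find
\[
\Omega^1_F\cong\co_F^{\,\dim F-1}\oplus\omega_F .
\]
So the canonical cover of $F$ is a connected projective manifold with trivial
cotangent bundle, hence an abelian variety. The theorem applies. \qed

\appendix

\section{On $p$-adic measures and point counts}

We show that two smooth varieties have the same point counts as soon as their
canonical measures, pushed down to a common base, differ by the absolute value
of a unit. The function is not assumed to be constant.

\subsection{Terminology}\label{places}
Let $R$ be a finitely generated domain which is smooth over $\Z$, and let $k$ be
its fraction field. By a \emph{place} of $R$, we mean an injective homomorphism
from $R$ to the ring of Witt vectors $\co=W(\Fq)$ of a finite field. We write
$K$ for the fraction field of $\co$ and normalize the absolute value by
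$|p|=q^{-1}$.

Every homomorphism $R\to\Fq$ lifts to a place. To see this, choose \'etale
coordinates at the given point of $\Spec R$. Lift their values to elements of
$\co$ which are algebraically independent over $\Q$. Hensel's lemma gives a
homomorphism $R\to\co$. It is injective, because $R$ is algebraic over the ring
generated by the coordinates.

Let $\cw$ be a smooth separated $R$-scheme of finite type and of relative
dimension $N$. For each place, $\cw(\co)$ carries a canonical measure, which is
given locally by the absolute value of a generator of $\Omega^N_{\cw/R}$
(cf.\ \cite{Weil}, \cite{Baty}). Every fibre of the reduction map
$\cw(\co)\to\cw(\Fq)$ has mass $q^{-N}$. The points lying on a closed subset of
$\cw_k$ of dimension less than $N$ form a set of measure zero.

\subsection{A comparison lemma}\label{comparison}
Let $\cw_1$ and $\cw_2$ be two such schemes, both of relative dimension $N$,
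with integral generic fibres $W_1$ and $W_2$. Let $S$ be a $k$-variety and let
$f_i:W_i^\circ\to S$ be morphisms defined on dense open subsets
$W_i^\circ\subset W_i$. For each place, let $\nu_i$ be the direct image on
$S(K)$ of the canonical measure on $\cw_i(\co)\cap W_i^\circ(K)$. Its total mass
is $q^{-N}\#\cw_i(\Fq)$.

\begin{lemma}
Suppose that there is a unit $u\in\co(S)^\times$ such that $\nu_2=|u|\,\nu_1$ at
every place. Then, after inverting a nonzero element of $R$, we have
$\#\cw_1(\Fq)=\#\cw_2(\Fq)$ for all $R\to\Fq$.
\end{lemma}

\begin{proof}
The hypothesis remains true when we invert an element of $R$. We first show that
the rational function $u\circ f_1$ is regular on $W_1$.

If not, it has a pole of order $e\geq1$ along a prime divisor, since $W_1$ is
smooth. After inverting an element of $R$, we can find
\begin{itemize}
\item an open subscheme of $\cw_1$ on which $u\circ f_1=t^{-e}v$, where $v$ is a
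unit and $t$ is a regular function whose zero scheme $\mathcal D$ is smooth and
surjective over $R$, of relative dimension $N-1$;
\item a closed subset $\mathcal E\subset\cw_2$, whose fibres over $R$ have
dimension less than $N$, such that $u\circ f_2$ extends to a regular function on
$\cw_2\setminus\mathcal E$.
\end{itemize}
Fix a homomorphism from $R$ to a finite field and let $\Fq$ run through the
finite extensions of this field. For each $q$, choose a place which lifts
$R\to\Fq$, and put
\[
\Theta=\{\sigma\in S(K)\mid |u(\sigma)|>1\}.
\]
On $\Theta$, we have $|u|\geq q$. Every point of $\cw_1(\co)\cap W_1^\circ(K)$
which reduces into $\mathcal D$ is mapped to $\Theta$. Every point of
$\cw_2(\co)\cap W_2^\circ(K)$ which is mapped to $\Theta$ reduces into
$\mathcal E$. Therefore
\[
q^{1-N}\#\mathcal D(\Fq)\;\leq\;q\,\nu_1(\Theta)\;\leq\;\nu_2(\Theta)
\;\leq\;q^{-N}\#\mathcal E(\Fq).
\]
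The right hand side tends to zero. By the Lang--Weil estimates \cite{LW}, the
left hand side is at least $1/2$ for infinitely many $q$. This is a
contradiction.

So $u\circ f_1$ is regular on $W_1$. After inverting an element of $R$, it is
regular on $\cw_1$. Then $|u|\leq1$ almost everywhere with respect to $\nu_1$,
at every place. Comparing total masses, we get
$\#\cw_2(\Fq)\leq\#\cw_1(\Fq)$. The opposite inequality follows if we exchange
$\cw_1$ and $\cw_2$ and replace $u$ by $u^{-1}$.
\end{proof}

\end{document}
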